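\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\title[Stabilization and uniform observability on tori]{Stabilization and uniform observability for Schr\"odinger equations on tori from space-time thick supports}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Schr\"odinger equation on a flat torus of any dimension, with a bounded non-negative damping depending measurably on time and space, is exponentially stable if and only if the damping is persistently exciting. The corresponding thickness condition characterizes the moving control supports that allow rapid stabilization. Both results rest on an observability estimate whose constant depends on the observation set only through its measure. Such an estimate was available on the circle, through Nazarov's theorem on lacunary series. It also shows that, in every dimension, toral eigenfunctions cannot be uniformly small on sets of a given measure.
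\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R^d/\Lambda$ be a flat torus. We study the control system
\begin{equation}\label{S}\tag{$S_\Omega$}
\partial_tu-i\Delta u=\one_\Omega(t,x)h(t,x),\qquad t>0,\ x\in\T,
\end{equation}
where $\Omega\subset[0,+\infty)\times\T$ is measurable, and the damped equation
\begin{equation}\label{D}\tag{$D_a$}
\partial_tu-i\Delta u+a(t,x)u=0,\qquad t>0,\ x\in\T,
\end{equation}
where $a$ is measurable, bounded and non-negative. No regularity and no periodicity in time are assumed. The relevant geometric condition is the following.

\begin{dfn}
Let $\gamma,T>0$. The damping $a$ is \emph{$(\gamma,T)$-persistently exciting} if
$$\forall s\geq0,\qquad\int_s^{s+T}\int_\T a(t,x)\dd x\dd t\geq\gamma T.$$
The set $\Omega$ is \emph{$(\gamma,T)$-thick} if $\one_\Omega$ has this property. We omit $(\gamma,T)$ when the property holds for some pair of parameters.
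\end{dfn}

Persistent excitation is a classical sufficient condition for the exponential stability of controllable dissipative systems in finite dimension. Hante, Sigalotti and Tucsnak \cite{HST} examined it in infinite dimension, for dampings that are switched on and off in time. They showed that it does not stabilize the locally damped wave equation. For the locally damped Schr\"odinger equation they obtained weak convergence of the solutions to zero. Whether the decay is exponential was not decided there, and we know of no answer on a torus or a box of dimension $d\geq2$. We prove that it is, for arbitrary space-time dampings, and that the condition is also necessary.

As observed in \cite{HST}, exponential decay calls for an observability estimate that is \emph{uniform} over all admissible observation sets. The known results on tori concern a fixed set. Observability holds from open sets \cite{Jaf,Kom,AnM}, see \cite{LBY,GMZ} for quantitative bounds. It holds from time-independent sets of positive measure when $d=2$ \cite{BZw}. Burq and Zhu \cite{BZh1,BZh2} treated space-time sets when $d=1$, various product sets, and measurable sets of times. They also reduced the case of any fixed set on the standard torus to a uniform integrability property of free solutions. The arguments for rough sets approximate $\one_\Omega$ by a smooth function and then work at frequencies far above those of the approximation. They do not control the constant when $\Omega$ oscillates as fast as the solution, which a persistently exciting damping may do.

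The closest uniform result is due to Nazarov \cite{Naz}. Suppose that each non-zero integer is a difference of two elements of $A\subset\mathbb Z$ in a bounded number of ways. Then functions with spectrum in $A$ are observable from any set $E$, with an explicit constant that depends on $E$ only through $|E|$. After the substitution $(m_1,m_2)\mapsto m_1+Nm_2$ with $N\to\infty$, this covers the Schr\"odinger equation on the circle and eigenfunctions on two-dimensional tori. The hypothesis on differences fails for paraboloids and spheres of higher dimension. We show that the uniformity survives in every dimension, although our constant is not explicit.

Our starting point is the uncertainty principle with an error term of Alphonse and Martin \cite[Proposition 5.2]{AM}, which builds on \cite{Kov,JM}. They discard the cubes on which some derivative violates a Bernstein estimate, at an arbitrarily small cost, and use quasi-analyticity on the other cubes. No quantitative control of the constants is required. The Schr\"odinger flow does not regularize, so we apply this argument at an anisotropic scale chosen from the solution itself. It shows that the set where a solution is small is nearly invariant under translations much longer than the wavelength. A poorly observed solution can then be split into poorly observed solutions that travel in independent directions. After many splittings the average of their densities is almost constant, which is a contradiction.

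We do not treat potentials, general domains, or non-periodic thick subsets of $\R^d$ (on the last question, see \cite{GK}).

\subsubsection*{Outline of the work}
The results are stated in Section \ref{results}. Section \ref{stab} derives the stabilization theorems from the observability estimate. Section \ref{waves} collects two properties of the densities $|u|^2$, and the observability estimate is proved in Section \ref{obs}. The Appendix contains the proof of an auxiliary integrability bound.

\subsubsection*{Notations}
\begin{enumerate}[label=\textbf{\arabic*.},leftmargin=*]
\item The torus carries its Haar probability measure $\mathrm dx$, and $|\Omega|$ is the measure of $\Omega$ for $\mathrm dt\dd x$.
\item The dual lattice $\Lambda^*$ is the set of $\xi\in\R^d$ such that $e^{ix\cdot\xi}$ is $\Lambda$-periodic. We always assume that \emph{its non-zero elements have length at least $1$}. Every flat torus satisfies this after a parabolic rescaling. All our constants are independent of $\Lambda$.
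\item Points of $X=\R\times\T$ are written $z=(t,x)$, and the dual variable is $\zeta=(\tau,\eta)$. The multipliers with symbols $m(\zeta)$ and $m(\eta)$ are $m(D)$ and $m(D_x)$.
\item A polytope of \emph{complexity} $m$ is a compact subset of $\R^d$ defined by at most $m$ affine inequalities. It may have empty interior.
\end{enumerate}

\section{Statement of the main results}\label{results}

We use the following notions.
\begin{enumerate}[label=$(\roman*)$,leftmargin=*]
\item An evolution equation is \emph{exponentially stable} at rate $\lambda>0$ if, for some $M\geq1$ and all $t\geq s\geq0$, every mild solution starting at time $s$ satisfies
\begin{equation}\label{decay}
\|u(t)\|_{L^2(\T)}\leq Me^{-\lambda(t-s)}\|u(s)\|_{L^2(\T)}.
\end{equation}
\item The system \eqref{S} is \emph{exponentially stabilizable} at rate $\lambda$ if \eqref{decay} holds with $h(t)=-K(t)u(t)$, for some bounded and strongly measurable family of operators $K(t)$ on $L^2(\T)$.
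\item It is \emph{rapidly stabilizable} if this can be achieved for every $\lambda>0$.
\end{enumerate}

\subsection{Stabilization}
Our first result characterizes the dampings that produce exponential decay.

\begin{thm}\label{damp}
Let $d\geq1$. The equation \eqref{D} is exponentially stable if and only if $a$ is persistently exciting. If $a$ is $(\gamma,T)$-persistently exciting, then $M$ and $\lambda$ in \eqref{decay} depend only on $d,\gamma,T$ and an upper bound for $\|a\|_\infty$.
\end{thm}

\begin{ex}
Let $\mathcal O=\prod_j(0,l_j)$ be a box and let $\omega\subset\mathcal O$ have positive measure. Consider
$$\partial_tu-i\Delta u+\alpha(t)\one_\omega(x)u=0\ \text{ in }\mathcal O,\qquad u=0\ \text{ on }\partial\mathcal O,$$
where $0\leq\alpha\leq1$ and $\int_s^{s+T}\alpha\geq\gamma T$ for all $s\geq0$. Extend $u$ by odd reflections and $\one_\omega$ by even reflections. Theorem \ref{damp} then gives \eqref{decay}, uniformly over all such signals $\alpha$. On boxes, the weak stability proved in \cite{HST} is therefore exponential stability.
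\end{ex}

With non-local feedbacks, any rate can be reached.

\begin{thm}\label{rapid}
The system \eqref{S} is exponentially stabilizable if and only if it is rapidly stabilizable, and this happens if and only if $\Omega$ is thick.
\end{thm}

\subsection{Uniform observability}
Both theorems follow from the next one, which is the core of the paper.

\begin{thm}\label{main}
For all $d\geq1$ and $\gamma,T>0$, there exists $C=C(d,\gamma,T)$ such that, for every measurable $\Omega\subset[0,T]\times\T$ with $|\Omega|\geq\gamma T$ and every $u_0\in L^2(\T)$,
\begin{equation}\label{obsineq}
\|u_0\|_{L^2}^2\leq C\int_\Omega|e^{it\Delta}u_0(x)|^2\dd t\dd x.
\end{equation}
\end{thm}

By duality, the cost of exact controls is bounded in terms of $d,\gamma,T$ alone. Taking $\Omega=[0,1]\times\omega$ gives the following consequence.

\begin{cor}
For all $d\geq1$ and $\gamma>0$, there exists $C$ such that $\|\varphi\|_{L^2(\T)}\leq C\|\varphi\|_{L^2(\omega)}$ for every Laplace eigenfunction $\varphi$ and every $\omega\subset\T$ of measure at least $\gamma$. Equivalently, the measure of $\{|\varphi|<s\|\varphi\|_{L^2(\T)}\}$ tends to $0$ with $s$, uniformly in $\varphi$.
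\end{cor}

The estimate also passes to the whole space. For fixed periodic subsets of the plane, see \cite{LBM}.

\begin{cor}\label{whole}
Let $\Omega\subset[0,T]\times\R^d$ be measurable and $\Lambda$-periodic in $x$, and suppose that its image in $[0,T]\times\T$ has measure at least $\gamma T$. Then \eqref{obsineq} holds for all $u_0\in L^2(\R^d)$, with the same constant.
\end{cor}

A lower bound for the mean of $\log|u|$ would imply Theorem \ref{main}, but there is no such bound.

\begin{ex}
Let $0<r<1$ and $w=re^{-it}$. By Jacobi's triple product formula,
$$u(t,x)=\sum_{m\in\mathbb Z}w^{m^2}e^{imx}=\prod_{m\geq1}(1-w^{2m})(1+w^{2m-1}e^{ix})(1+w^{2m-1}e^{-ix}).$$
The mean of $\log|u|$ on $[0,2\pi]^2$ is zero, whereas $\|u(0)\|_{L^2}\to+\infty$ as $r\to1$.
\end{ex}

\section{(Rapid) stabilization of Schr\"odinger equations}\label{stab}

In this section we assume Theorem \ref{main}. By time translation, it applies on every interval $[s,s+T]$ with the same constant. The two sufficiency arguments are classical, see \cite{Har,HST} and \cite{Sle} respectively.

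\subsection{Proof of Theorems \ref{damp} and \ref{rapid}: necessary parts}
Assume \eqref{decay} and fix $T$ with $Me^{-\lambda T}\leq1/2$. Take $u(s)=1$, so that $|\int_\T u(s+T)\dd x|\leq1/2$, and integrate the equation over $I=[s,s+T]\times\T$. For \eqref{D} and \eqref{S} respectively, we obtain
$$\frac12\leq\int_Ia|u|\leq M\Big(T\|a\|_\infty\int_Ia\Big)^{1/2},\qquad
\frac12\leq\int_{\Omega\cap I}|Ku|\leq M\sup_t\|K(t)\|\,\big(T|\Omega\cap I|\big)^{1/2}.$$
These are the required lower bounds, uniformly in $s$.

\subsection{Proof of Theorem \ref{damp}: sufficient part}
Let $I$ be as above and $v(t)=e^{i(t-s)\Delta}u(s)$. Duhamel's formula gives
$$\|\sqrt a\,v\|_{L^2(I)}\leq(1+T\|a\|_\infty)\|\sqrt a\,u\|_{L^2(I)}.$$
The set $I\cap\{a\geq\gamma/2\}$ has measure at least $\gamma T/(2\|a\|_\infty)$. Applying Theorem \ref{main} to $v$ on this set, we find $c\in(0,1)$, independent of $s$, such that
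$$\|u(s)\|_{L^2}^2-\|u(s+T)\|_{L^2}^2=2\int_Ia|u|^2\geq c\|u(s)\|_{L^2}^2.$$
Since $\|u(t)\|_{L^2}$ is non-increasing, iteration yields \eqref{decay}.

\subsection{Proof of Theorem \ref{rapid}: sufficient part}
Let $\lambda>0$ and set
$$B(t)=e^{-it\Delta}\one_\Omega(t,\cdot)e^{it\Delta},\qquad Q(t)=\int_t^{+\infty}e^{-\lambda(t'-t)}B(t')\dd t'.$$
Theorem \ref{main} gives $C^{-1}e^{-\lambda T}\leq Q(t)\leq\lambda^{-1}$. Choose $K(t)=e^{it\Delta}Q(t)^{-1}e^{-it\Delta}$. Then $v=e^{-it\Delta}u$ solves $v'=-BQ^{-1}v$. Since $Q'=\lambda Q-B$ in the strong sense,
$$v(t)=e^{-\lambda(t-s)}Q(t)Q(s)^{-1}v(s).$$
Hence \eqref{decay} holds with $M=C\lambda^{-1}e^{\lambda T}$.

\section{Waves and their densities}\label{waves}

\subsection{Notion of wave}
Let $1<q<2$. A \emph{wave} is a function on $X$ of the form
$$f(t,x)=\sum_{\xi\in\Xi}f_\xi(t)e^{i(x\cdot\xi-t|\xi|^2)}.$$
Here the set of \emph{frequencies} $\Xi\subset\Lambda^*$ is finite, and the $f_\xi\in L^{2q}(\R)$ take values in a Hilbert space and have Fourier support in $[-1/4,1/4]$. We set $[f]^2=\sum_\xi\|f_\xi\|_{2q}^2$.

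For $\zeta=(\tau,\eta)$, let $\ell_\zeta(v)=\tau+2v\cdot\eta$. For $K\subset\R^d$, let
$$\Gamma(K)=\{\zeta:\ell_\zeta\text{ takes both a positive and a negative value on }K\}.$$
Then
\begin{equation}\label{spec}
\text{the spectrum of }\ |f|^2-\sum_\xi|f_\xi|^2\ \text{ lies in }\Gamma(\Xi).
\end{equation}
Indeed, the term indexed by $\xi\neq\xi'$ involves only those $\zeta$ with $\eta=\xi-\xi'$ and $|\tau+|\xi|^2-|\xi'|^2|\leq1/2$. For these, $\ell_\zeta(\xi)\geq|\eta|^2-1/2>0$ and $\ell_\zeta(\xi')\leq1/2-|\eta|^2<0$.

We shall need to know that waves do not concentrate on small sets.

\begin{prop}\label{integ}
There exist $q\in(1,2)$ and $C$, depending only on $d$, such that $\|f\|_{L^{2q}(X)}\leq C[f]$ for all waves $f$.
\end{prop}

On the circle, bounds of this type go back to Zygmund \cite{Zyg}, and the sharp range of exponents was reached in \cite{DFGGL}. In higher dimension, decoupling \cite{BD} gives them with a small power loss in the frequency, which we cannot afford. Proposition \ref{integ} serves here only as a tool, and a proof is included in the Appendix.

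\subsection{An averaging lemma}
The next lemma says that an average of densities is flat when no hyperplane cuts many of the frequency sets. Its $L^2$ part is the orthogonality used in the high-low method \cite{GMW}. We call \emph{sector} a set
$$Z=\{(\tau,\eta):|\eta_j|\leq|\eta_d|/d\ \text{ for all }j<d\},$$
written in some orthonormal coordinates of $\R^d$.

\begin{lem}\label{aver}
Let $1<q<2$, and let $Z$ be a sector or the whole space. Let $K_j$ be finitely many polytopes of complexity $m$, with weights $\mu_j\geq0$ such that $\sum\mu_j\leq1$ and $\sum\mu_j\one_{\Gamma(K_j)}\leq\kappa$ on $Z$. If $g_j\in L^q\cap L^2(X)$ has spectrum in $\Gamma(K_j)$, then
$$\Big\|\one_Z(D)\sum_j\mu_jg_j\Big\|_q\leq Cm^C\kappa^c\max_j\|g_j\|_q,$$
where $c,C>0$ depend only on $d$ and $q$.
\end{lem}

\begin{proof}
Fix $1<r<q$. For $v\in\R^{1+d}$, the multiplier $\operatorname{sgn}(v\cdot\zeta)$ is, up to a constant, the Hilbert transform along the flow $z\mapsto z+sv$. It is bounded on $L^r(X)$ uniformly in $v$, by the theorem of M.~Riesz and transference \cite{Cal}. So are the indicators of $\{v\cdot\zeta>0\}$ and $\{v\cdot\zeta=0\}$, which are polynomials in it.

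A cone defined by $N$ linear inequalities is the sum of a subspace and of a pointed cone with at most $N^{d+1}$ extreme rays. Triangulate the latter without adding rays. This splits the original cone into at most $CN^C$ disjoint sets, each described by at most $d+1$ conditions of the two types above. Its indicator is therefore an $L^r$ multiplier of norm at most $CN^C$.

The polytope $K_j$ has at most $m^d$ vertices. The complement of $\Gamma(K_j)$ is the union of the cone $\{\ell_\zeta\geq0\text{ at all vertices}\}$ and of its opposite. Likewise, $Z$ is a union of two polyhedral cones. By inclusion-exclusion, the operator
$$(g_j)_j\longmapsto\sum_j\mu_j\one_{Z\cap\Gamma(K_j)}(D)g_j$$
has norm at most $Cm^C$ from $L^r(\mu\otimes\mathrm dz)$ to $L^r(X)$. By Plancherel's theorem and the Cauchy--Schwarz inequality, its norm at the exponent $2$ is at most $\sqrt\kappa$. The Riesz--Thorin theorem concludes the proof.
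\end{proof}

\section{Proof of the uniform observability results}\label{obs}

We equip $[0,T]\times\T$ with the probability measure $\PP=T^{-1}\mathrm dt\dd x$, and norms on its subsets refer to $\PP$. A \emph{solution} is a finite sum $u=\sum c_\xi e^{i(x\cdot\xi-t|\xi|^2)}$. Its $L^2$ norm is $\|u\|=(\sum|c_\xi|^2)^{1/2}$, and we set $\mu_u=\sum|c_\xi|^2\delta_\xi$.

Fix a Schwartz function $\chi(t)$ with spectrum in $[-1/4,1/4]$ and $|\chi|\geq1$ on $[0,T]$. Proposition \ref{integ}, applied to the wave $\chi u$, and H\"older's inequality give
\begin{equation}\label{UI}
\|u\|_{L^2(E)}^2\leq C_0\,\PP(E)^{1-1/q}\|u\|^2
\end{equation}
for every measurable set $E$, with $C_0=C_0(d,T)$.

\subsection{An uncertainty principle with an error term}
Let $1\leq k\leq d$ and $h_1,\dots,h_k\in\R^d$. We write
\begin{equation}\label{coord}
\pi\xi=(h_i\cdot\xi)_{i\leq k},\qquad z+y=\Big(t,x+\sum_iy_ih_i\Big)\quad\text{for }y\in\R^k.
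\end{equation}
The following lemma is proved by the method of \cite[Proposition 5.2]{AM}.

\begin{lem}\label{UP}
For all $R,\kappa,s'>0$, there exists $s=s(d,R,\kappa,s')>0$ with the following property. Let $\|u\|=1$, and suppose that $\mu_u\{\pi\xi\notin Q_0\}\leq s$ for some translate $Q_0$ of $[0,1]^k$. Then
$$\forall\,|y|\leq R,\qquad\PP\big\{z:|u(z)|\leq s,\ |u(z+y)|>s'\big\}\leq\kappa.$$
\end{lem}

\begin{proof}
Let $\kappa'=\kappa/(2^d+3)$ and $Q=[-2R,2R]^k$. Write $u=u_1+u_2$, where $u_1$ contains the frequencies with $\pi\xi\in Q_0$. If $b$ is the centre of $Q_0$, the functions $\varphi_z(y)=e^{-ib\cdot y}u_1(z+y)$ satisfy the Bernstein estimates
$$\forall\beta\in\mathbb N^k,\qquad\int\|\partial^\beta\varphi_z\|_{L^2(Q)}^2\dd\PP(z)\leq|Q|.$$
Let $\mathcal C$ be the class of smooth functions $\varphi$ on $Q$ such that
$$\forall\beta\in\mathbb N^k,\qquad\|\partial^\beta\varphi\|_{L^2(Q)}^2\leq2^{k+|\beta|}|Q|/\kappa'.$$
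Call the cube $z+Q$ good if $\varphi_z\in\mathcal C$, and bad otherwise. The probability of a bad cube is at most $\kappa'\sum_\beta2^{-k-|\beta|}=\kappa'$.

By the Sobolev embedding, $\mathcal C$ is compact in $C^0(Q)$ and consists of analytic functions. Hence there is $s_1\in(0,s'/2]$ such that
$$\varphi\in\mathcal C,\quad\sup_Q|\varphi|\geq s'/2\qquad\Longrightarrow\qquad|\{y\in Q:|\varphi(y)|\leq2s_1\}|\leq\kappa'|Q|.$$
Otherwise, a uniform limit would be a non-zero analytic function vanishing on a set of positive measure.

By translation invariance, $\PP\{|u_1(z)|\leq2s_1,\ |u_1(z+y)|>s'/2\}$ equals the probability that $|\varphi_z(y')|\leq2s_1$ and $|\varphi_z(y'+y)|>s'/2$, where $y'$ is uniform in $[-R,R]^k$ and independent of $z$. Bad cubes contribute at most $\kappa'$ and good cubes at most $2^k\kappa'$. Finally, with $s=\min(s_1,\kappa's_1^2)$, we have $\PP\{|u_2|>s_1\}\leq\kappa'$. Using this at $z$ and at $z+y$ proves the lemma.
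\end{proof}

\subsection{Splitting poorly observed solutions}
Suppose that Theorem \ref{main} fails for some $d,\gamma,T$. By density, there are tori $\T_n$, sets $\Omega_n$ with $\PP(\Omega_n)\geq\gamma$, and solutions $u_n$ such that
$$\|u_n\|=1,\qquad\|u_n\|_{L^2(\Omega_n)}\to0.$$
We fix $\T_n$ and $\Omega_n$, and we call \emph{unobserved} any sequence of solutions with these two properties. The idea of producing further small functions from translates of a given one goes back to \cite{AB,Naz}.

\begin{prop}\label{split}
Let $(u_n)$ be unobserved. After extraction of a subsequence, there are $1\leq k\leq d$, unobserved sequences $(v_n^0),\dots,(v_n^k)$ and polytopes $K_n^0,\dots,K_n^k$ of complexity $2d$ such that:
\begin{enumerate}[label=$(\roman*)$]
\item the frequencies of $v_n^j$ are frequencies of $u_n$ and lie in $K_n^j$;
\item $\Gamma(K_n^0)\cap\dots\cap\Gamma(K_n^k)=\emptyset$.
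\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: reductions.} Let $k$ be the least integer such that, along a subsequence, $\mu_{u_n}(H_n)\to1$ for some $k$-dimensional affine subspaces $H_n$. We drop the frequencies outside $H_n$ and renormalize. The sequence remains unobserved. We have $k\geq1$, since otherwise $|u_n|=1$. By minimality, there is $\alpha_0>0$ such that, for large $n$, every hyperplane of $H_n$ has mass less than $1-\alpha_0$.

After a further extraction, the laws of $|u_n|$ converge weakly to a probability measure $\varrho$ on $[0,+\infty)$. Choose $s_n\to0$ so slowly that the sets $E_n=\{|u_n|\leq s_n\}$ satisfy $\liminf\PP(E_n)\geq\varrho(\{0\})$ and $\PP(\Omega_n\setminus E_n)\to0$. Then
\begin{equation}\label{gap}
\vartheta(s):=\limsup_n\PP\{s_n<|u_n|\leq s\}\leq\varrho((0,s])\underset{s\to0}{\longrightarrow}0.
\end{equation}
Fix $\eps>0$. By a diagonal argument, it suffices to find, for all large $n$, non-zero solutions $v^j$ satisfying $(i)$, $(ii)$ and $\|v^j\|_{L^2(\Omega_n)}\leq\eps\|v^j\|$.

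\smallskip
\emph{Step 2: choice of the constants.} Set $c_0=1/(4\sqrt d)$ and $r=c_0/(20d(d+1))$. Fix a real function $\phi\in C_c^\infty((-1,1)^k)$ with $\int\phi^2=1$, and let $\nu$ be the probability measure $(2\pi)^{-k}r^k|\widehat\phi(ry)|^2\dd y$. We choose the following constants, in this order and independently of $n$:
\begin{itemize}
\item $R,\kappa>0$ with $\nu\{|y|>R\}+C_0(4\kappa)^{1-1/q}\leq\eps^2/4$;
\item $s'>0$ with $\vartheta(s')<\kappa$, and then $s$ given by Lemma \ref{UP};
\item $0<\alpha\leq\min(\alpha_0,s/d)$, and an integer $m\geq1$ with $4^m\alpha\geq4$;
\item $\theta>0$ with $8\theta^2\leq\alpha$ and $m^3\theta+m\vartheta(2\sqrt\theta)<\kappa$.
\end{itemize}
From now on $n$ is large in terms of these constants. We omit it from $u,E,\Omega,H$, and write $\mu=\mu_u$.

\smallskip
\emph{Step 3: the scale of the solution.} Let $\mathcal K$ be the set of vectors $h$ parallel to $H$ such that $\mu\{h\cdot\xi\in I\}\geq1-\alpha$ for some closed interval $I$ of length $1$. There are finitely many sets of frequencies of mass at least $1-\alpha$, and each of them affinely spans $H$. So $\mathcal K$ is a compact neighbourhood of $0$ in the direction space of $H$.

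Choose $h_1,\dots,h_k\in\mathcal K$ spanning the largest volume. By Cramer's rule, all elements of $\mathcal K$ have coordinates in $[-1,1]$ in this basis. We use the notation \eqref{coord} and identify $H$ with $\R^k$ through $\pi$.

Call \emph{normalized} an affine function $L(\xi)=e\cdot\xi-c$ on $\R^k$ with $|e|=1$. The vector $e/(2c_0)$ lies outside $[-1,1]^k$, so
\begin{equation}\label{spread}
\mu\{|L|>c_0\}>\alpha\qquad\text{for every normalized }L.
\end{equation}
On the other hand, the mass outside some unit cube is at most $k\alpha\leq s$. Lemma \ref{UP} and the choice of $s'$ give
\begin{equation}\label{inv}
\forall\,|y|\leq R,\qquad\PP\big((E+y)\setminus E\big)\leq2\kappa.
\end{equation}

\smallskip
\emph{Step 4: moving the mass away from a hyperplane.} Fix a normalized $L$. The function
$$p(h)=\|(e^{ihL(D_x)}-1)u\|^2=\int|e^{ihL}-1|^2\dd\mu$$
vanishes at $0$, and its mean over $h>0$ is $2\mu\{L\neq0\}>\theta^2$. Let $h>0$ be the first point where $p(h)=\theta^2$, and set
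$$w=(e^{ihL(D_x)}-1)^mu.$$
Jensen's inequality gives $\|w\|\geq\theta^m$.

When $h|L|\geq1$, the mean of $|e^{ih'L}-1|^2$ over $h'\in[0,h]$ is at least $1/4$. Since $p\leq\theta^2$ on $[0,h]$, we get $\mu\{h|L|\geq1\}\leq4\theta^2\leq\alpha/2$. By \eqref{spread}, the set $\{c_0<|L|<1/h\}$ has mass at least $\alpha/2$. Therefore
$$\|w\|^2\geq\frac\alpha2\Big(\frac{hc_0}2\Big)^{2m},\qquad\text{whereas}\qquad\mu_w\{|L|\leq c_0/4\}\leq\Big(\frac{hc_0}4\Big)^{2m}.$$
By the choice of $m$,
\begin{equation}\label{far}
\mu_w\{|L|>c_0/4\}\geq\|w\|^2/2.
\end{equation}

Next, let $E'$ be the set of $z$ such that $z+jhe\in E$ for all $0\leq j\leq m$. The binomial formula shows that $|w|\leq2^ms_n$ on $E'$. For $j\leq m$ we have $\|(e^{ijhL(D_x)}-1)u\|\leq m\theta$. Hence, outside a set of probability $m^2\theta$, the points $z\in E$ satisfy $|u(z+jhe)|\leq s_n+\sqrt\theta\leq2\sqrt\theta$. By \eqref{gap} and the choice of $\theta$, it follows that $\PP(E\setminus E')\leq\kappa$.

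Together with \eqref{inv}, this gives $\PP((\Omega+y)\setminus E')\leq4\kappa$ for $|y|\leq R$. We now apply \eqref{UI} to $w$, and obtain
\begin{equation}\label{small}
\int\|w\|_{L^2(\Omega+y)}^2\dd\nu(y)\leq\Big(\frac{\eps^2}4+\frac{4^ms_n^2}{\theta^{2m}}\Big)\|w\|^2<\frac{\eps^2}2\|w\|^2.
\end{equation}
How large $n$ must be does not depend on $L$.

\smallskip
\emph{Step 5: localization in frequency.} Let $\mathcal B$ be the set of $b\in\R^k$ for which there is a non-zero solution $v$ with $\|v\|_{L^2(\Omega)}\leq\eps\|v\|$, whose frequencies are frequencies of $u$ lying in $b+[-r,r]^k$. This set is bounded.

For $w$ as in Step 4, set $w^b=\phi((D_x-b)/r)w$. Then
$$w^b(z)=(2\pi)^{-k}r^k\int\widehat\phi(ry)e^{-ib\cdot y}w(z+y)\dd y,$$
so that $r^{-k}\int|w^b(z)|^2\dd b=\int|w(z+y)|^2\dd\nu(y)$ by Plancherel's theorem. From \eqref{small}, \eqref{far} and $\sqrt k\,r\leq c_0/8$, we deduce that
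$$r^{-k}\int\|w^b\|_{L^2(\Omega)}^2\dd b<\frac{\eps^2}2\|w\|^2\leq\eps^2r^{-k}\int_{|L(b)|\geq c_0/8}\|w^b\|^2\dd b.$$
Consequently,
\begin{equation}\label{wide}
\sup_{\mathcal B}|L|\geq c_0/8\qquad\text{for every normalized }L.
\end{equation}

In particular, $\mathcal B$ affinely spans $\R^k$. Choose $b_0,\dots,b_k\in\mathcal B$ spanning a simplex whose volume is at least half the supremum. All points of $\mathcal B$ then have barycentric coordinates in $[-2,2]$. Let $K^j\subset H$ be the cube $b_j+[-r,r]^k$, and let $v^j$ be the solution attached to $b_j$.

If $(ii)$ failed, some normalized $L$ would vanish at a point of each $K^j$. We would get $|L(b_j)|\leq\sqrt k\,r$ for all $j$, and so $|L|\leq2(k+1)\sqrt k\,r\leq c_0/10$ on $\mathcal B$. This contradicts \eqref{wide}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Fix an integer $m\geq1$. Apply Proposition \ref{split} to an unobserved sequence, then to each of the resulting sequences, and so on for $m$ generations. This takes finitely many extractions. Give weight $1$ to the root, and share the weight of each node equally among its children.

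Let $(v_n^j)$ be the leaves and $\mu_j$ their weights. Let $K_n^j$ be the intersection of the $m$ polytopes on the branch leading to the leaf $j$. It contains the frequencies of $v_n^j$ and has complexity $2dm$. By $(ii)$, for a given $\zeta$, each node has a child whose polytope $K$ satisfies $\zeta\notin\Gamma(K)$. Hence
$$\sum_j\mu_j\one_{\Gamma(K_n^j)}\leq\Big(\frac d{d+1}\Big)^m.$$
By \eqref{spec}, the function $|\chi|^2(|v_n^j|^2-1)$ has spectrum in $\Gamma(K_n^j)$. By Proposition \ref{integ}, its norm in $L^q(X)$ is bounded in terms of $d$ and $T$. Lemma \ref{aver} yields
$$\int\Big|\sum_j\mu_j|v_n^j|^2-1\Big|\dd\PP\leq Cm^C\Big(\frac d{d+1}\Big)^{cm}.$$
Choose $m$ so that the right-hand side is at most $\gamma/2$. Then $\sum_j\mu_j\|v_n^j\|_{L^2(\Omega_n)}^2\geq\gamma/2$ for all $n$. But there are finitely many leaves, and each is unobserved. This contradiction proves Theorem \ref{main}.

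\subsection{Proof of Corollary \ref{whole}}
The Floquet transform decomposes $L^2(\R^d)$ as the direct integral of the spaces $e^{ib\cdot x}L^2(\T)$, with $b\in\R^d/\Lambda^*$. Both $e^{it\Delta}$ and the multiplication by $\one_\Omega(t,\cdot)$ act fibre by fibre. On each fibre,
$$|e^{it\Delta}(e^{ib\cdot x}v)|(x)=|e^{it\Delta}v|(x-2tb).$$
The map $(t,x)\mapsto(t,x-2tb)$ preserves measure. So Theorem \ref{main} applies with a constant independent of $b$, and it remains to integrate in $b$.

\section{Appendix}

We prove Proposition \ref{integ}. The proof uses Lemma \ref{aver}, but nothing from Section \ref{obs}. The passage between linear and multilinear bounds is in the spirit of \cite{BG}. Proposition \ref{mini} draws on the computations of Stein and Weiss \cite{SW} with powers of harmonic functions, on the monotonicity method of \cite{BCT}, and on the use of positivity with Fourier constraints in \cite{DPR}.

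\subsection{A Littlewood--Paley estimate for a minimum}\label{LP}
Fix linear coordinates on $\R^{1+d}$, which acts on $X$ by translations. Lengths, derivatives, multipliers and the Poisson kernel $P_y$ refer to these coordinates, and no constant will depend on their choice. For a non-zero function $F\geq0$ in $L^q(X)$, write $F(z,y)=P_y*F(z)$. In this subsection, $\nabla$ and $\Delta$ act in $(z,y)$. The explicit form of $P_y$ gives $|\nabla^jF|\leq Cy^{-j}F$ for $j\leq2$ and, when $y\leq s$,
\begin{equation}\label{harnack}
F(z+v,y)\leq C\Big(1+\frac{|v|}y\Big)^{d+2}F(z,y),\qquad\frac ys\leq\frac{F(z,y)}{F(z,s)}\leq\Big(\frac sy\Big)^{d+1}.
\end{equation}

Let $G$ be a weighted geometric mean of such extensions, and $\Phi(y)=\int G^q\dd z$. Then $\Phi$ is continuous on $[0,+\infty)$ and tends to $0$ at infinity. Moreover, $|y\Phi'|\leq C\Phi$ and $\Phi''=\int\Delta(G^q)\dd z$. Integrating by parts, along a sequence $\epsilon\to0$ for which $\epsilon\Phi'(\epsilon)\to0$, we get
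\begin{equation}\label{green}
\int G(z,0)^q\dd z=\lim\int_\epsilon^{1/\epsilon}\!\!\int y\,\Delta(G^q)\dd z\dd y.
\end{equation}
In particular, $q(q-1)\iint yF^{q-2}|\nabla F|^2=\|F\|_q^q$. Below, $\psi(yD)F$ always denotes the multiplier applied to the boundary function.

\begin{lem}\label{square}
Let $1<q<2$ and $\psi\in C_c^\infty(\R^{1+d}\setminus\{0\})$. If $g$ is real and $|g|\leq W\in L^q(X)$, then
$$\iint W(z,y)^{q-2}|\psi(yD)g|^2\,\frac{\mathrm dz\dd y}y\leq C_{q,\psi}\|g\|_q^q.$$
\end{lem}

\begin{proof}
Since $q<2$, by treating $g_+$ and $g_-$ separately we may assume that $g=W$. Then $\psi(yD)W$ is a sum of convolutions of the functions $y\partial_{z_j}W(\cdot,y)$ with Schwartz kernels at scale $y$. By the Cauchy--Schwarz inequality and \eqref{harnack}, the integral is at most $C\iint yW^{q-2}|\nabla W|^2$.
\end{proof}

\begin{prop}\label{mini}
Let $k\leq d$, and let $\psi_0,\dots,\psi_k\in C_c^\infty(\R^{1+d}\setminus\{0\})$ have sum $1$ on $\{1\leq|\zeta|\leq2\}$. Set $\beta=1/(4(d+1)(d+2))$. For every $q\in(1,5/4]$ close enough to $1$, in terms of $d$ and the $\psi_i$, there exists $C$ such that
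$$\|\min_iF_i\|_q^q\leq C\delta^\beta\|W\|_q^q+C\delta^{-2}\sum_i\iint_{\mathcal G}W^{q-2}|\psi_i(yD)F_i|^2\,\frac{\mathrm dz\dd y}y$$
whenever $0\leq F_i\leq W\in L^q(X)$ and $0<\delta<1$. Here $\mathcal G=\{(z,y):\min_iF_i(z,y)\geq\delta W(z,y)\}$.
\end{prop}

\begin{proof}
We may assume that no $F_i$ vanishes identically. In this proof, constants without a subscript do not depend on $q$. For $y>0$, set
$$h_i=F_i/W\leq1,\qquad b_i=\nabla\log h_i,\qquad G=W\prod_ih_i^\beta,\qquad w=G^q/W^2,$$
$$\mathcal E=\iint yw|\nabla W|^2,\qquad\mathcal D=\iint yG^q\sum_i|b_i|^2.$$
Since $w\leq W^{q-2}$, the quantity $\mathcal E$ is finite. The functions $W$ and $F_i$ are harmonic, so
\begin{align*}
\frac{\Delta(G^q)}{qG^q}&=(q-1)\Big|\nabla\log W+\beta\sum b_i\Big|^2-\beta\sum|b_i|^2+\beta^2\Big|\sum b_i\Big|^2\\
&\leq2(q-1)|\nabla\log W|^2-\frac\beta4\sum|b_i|^2.
\end{align*}
As $G\geq\min F_i$, formula \eqref{green} gives
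\begin{equation}\label{a1}
\|\min_iF_i\|_q^q+\frac\beta4\mathcal D\leq3(q-1)\mathcal E.
\end{equation}

We now bound $\mathcal E$. By \eqref{harnack} and the choice of $\beta$,
$$w(z,y)\leq C\max\big((s/y)^{3/2},(y/s)^C\big)(1+|v|/s)^C\,w(z+v,s)$$
for all $y,s>0$. Let $\psi=\sum\psi_i$. Take a smooth radial function $\varphi$ supported in $\{1<|\zeta|<2\}$, with $\int_0^\infty\varphi(s\zeta)\dd s/s=1$ for $\zeta\neq0$. Since $\varphi=\varphi\psi$,
$$y\nabla W(\cdot,y)=\int_0^\infty K_{y,s}*\psi(sD)W\,\frac{\mathrm ds}s,\qquad\widehat K_{y,s}(\zeta)=y(i\zeta,-|\zeta|)e^{-y|\zeta|}\varphi(s\zeta).$$
We have $|K_{y,s}|\leq C(y/s)e^{-y/(2s)}k_s$, where $k_s(v)=s^{-d-1}(1+|v|/s)^{-N}$ and $N$ is large and fixed. By the Cauchy--Schwarz inequality,
$$|y\nabla W|^2\leq C\int_0^\infty(y/s)^{7/4}e^{-y/(2s)}\,k_s*|\psi(sD)W|^2\,\frac{\mathrm ds}s.$$
Multiply by $w/y$ and integrate. Since $7/4>3/2$, we obtain
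\begin{equation}\label{a2}
\mathcal E\leq C\sum_i\iint w\,|\psi_i(yD)W|^2\,\frac{\mathrm dz\dd y}y.
\end{equation}

Let $K^i_y$ be the kernel of $e^{y|D|}\psi_i(yD)$, which is a Schwartz function at scale $y$. Then
$$R_i:=\psi_i(yD)W-\frac{\psi_i(yD)F_i}{h_i(z,y)}=\int K^i_y(v)W(z-v,y)\Big(1-\frac{h_i(z-v,y)}{h_i(z,y)}\Big)\dd v.$$
By \eqref{harnack}, the last bracket is bounded in modulus by $C|v|(1+|v|/y)^C\int_0^1|b_i(z-\theta v,y)|\dd\theta$. The Cauchy--Schwarz inequality and \eqref{harnack} then give $\iint w|R_i|^2\dd z\dd y/y\leq C\mathcal D$.

In \eqref{a2}, we use this bound on $\mathcal G$, where $h_i\geq\delta$. Outside $\mathcal G$ we have $w\leq\delta^\beta W^{q-2}$, and we use Lemma \ref{square}. Thus
$$\mathcal E\leq C\mathcal D+C_q\delta^\beta\|W\|_q^q+C\delta^{-2}\sum_i\iint_{\mathcal G}W^{q-2}|\psi_i(yD)F_i|^2\,\frac{\mathrm dz\dd y}y.$$
When $3(q-1)C\leq\beta/4$, the term $C\mathcal D$ is absorbed in \eqref{a1}.
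\end{proof}

\subsection{Partitions of the frequencies}
We use the following case of the cutting lemma \cite{CF,Mat}. Given finitely many weighted hyperplanes in $\R^d$, any box is the union of at most $C(d)$ closed $d$-dimensional simplices such that the hyperplanes meeting the interior of any one simplex carry at most half of the total weight.

Fix a sector $Z$. In its coordinates, call \emph{admissible} an affine function $L(v)=v_d+\sum_{j<d}a_jv_j+b$ with all $|a_j|\leq1/d$.

\begin{lem}\label{part}
Let $\Xi\subset\R^d$ be finite, with weights $\mu$ of total mass at most $1$, and let $m\geq1$. There is a partition of $\Xi$ into at most $C^m$ parts $B$, each contained in a polytope $K_B$ of complexity $Cm$, such that:
\begin{enumerate}[label=$(\roman*)$]
\item $\sum_B\mu(B)\one_{\Gamma(K_B)}\leq2^{-m}$ on $Z$;
\item for any two parts, some admissible function is non-negative on one and non-positive on the other.
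\end{enumerate}
\end{lem}

\begin{proof}
Let $K$ be a cube containing $\Xi$. If $\zeta\in Z\cap\Gamma(K)$, then $\ell_\zeta$ is a multiple of an admissible function whose parameters $(a,b)$ lie in a fixed box. Apply the cutting lemma in this box to the hyperplanes $\{(a,b):L(\xi)=0\}$, with weights $\mu(\xi)$. The vertices of the simplices give at most $C$ admissible functions. Sort the points of $\Xi$ according to the signs ($+$, $-$ or $0$) of these functions. For each class $B$, let $K_B$ be the intersection of $K$ with the corresponding closed half-spaces and hyperplanes.

Suppose that $L$ belongs to a simplex whose interior misses the hyperplane of some $\xi\in B$. The vertex functions of this simplex are all non-negative, or all non-positive, at $\xi$. The same then holds on $K_B$, so $L$ does not change sign there. This proves the lemma for $m=1$, with $\mu(\Xi)/2$ in $(i)$. Repeating the construction within each pair $(B,K_B)$ gives the general case.
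\end{proof}

\subsection{Proof of Proposition \ref{integ}}
Set $\epsilon_k=(100d)^{k-d-1}$ for $0\leq k\leq d$. Sets $\Xi_0,\dots,\Xi_k$ form a \emph{$k$-configuration} if there are $\xi_*\in\R^d$, $\rho>0$ and orthonormal vectors $e_1,\dots,e_k$ such that
$$\Xi_0-\xi_*\subset\{|v|\leq\epsilon_0\rho\},\qquad\Xi_i-\xi_*\subset\{v\cdot e_i\geq\rho,\ |v-(v\cdot e_i)e_i|\leq\epsilon_k\,v\cdot e_i\}\quad(i\geq1).$$
Fix $N$. Let $A_k$ be the supremum of $\|\min_i|f_i|^2\|_q$ over all waves $f_0,\dots,f_k$ with $[f_i]\leq1$ and at most $N$ frequencies each, whose frequency sets form a $k$-configuration. Put $A_{d+1}=0$ and $A=A_0$. Every finite set is a $0$-configuration, so $\|f\|_{2q}^2\leq A[f]^2$ for waves with at most $N$ frequencies. Also $1\leq A\leq N$.

We claim that, for a suitable $q=q(d)$, all $0\leq k\leq d$ and all $\eps>0$,
\begin{equation}\label{induction}
A_k\leq\eps A+C_\eps(1+A_{k+1}),
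\end{equation}
with $C_\eps$ independent of $N$. Downward induction on $k$ then gives $A\leq A/2+C$, which is Proposition \ref{integ}. It remains to prove \eqref{induction}.

\smallskip
\emph{Step 1: the multipliers.} Let $f_0,\dots,f_k$ be as in the definition of $A_k$, and $F_i=|f_i|^2$. We apply Subsection \ref{LP} in the coordinates $(-2\rho t,x-2t\xi_*)$, in which spatial translations keep their length. The dual coordinates are $(\sigma,\eta)$, with $\sigma=-\ell_\zeta(\xi_*)/(2\rho)$.

If $\zeta\in\Gamma(\Xi_i)$, then $\rho\sigma=v\cdot\eta$ for some $v$ in the convex hull of $\Xi_i-\xi_*$. So $\Gamma(\Xi_i)$ is disjoint from the open cone $\mathcal U_i$, where
$$\mathcal U_0=\{|\sigma|>\epsilon_0|\eta|\},\qquad\mathcal U_i=\{|e_i\cdot\eta|>|\sigma|+\epsilon_k|\eta|\}\quad(i\geq1).$$
These cones cover $\R^{1+d}\setminus\{0\}$ together with
$$\mathcal U=\{|\sigma|<2\epsilon_0|\eta|,\ |e_i\cdot\eta|<3\epsilon_k|\eta|\text{ for }1\leq i\leq k\},$$
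which is empty when $k=d$. We can therefore choose the functions of Proposition \ref{mini} as follows. For $i\geq1$, $\psi_i$ is supported in $\mathcal U_i$. Moreover $\psi_0=\psi'+\sum_Z\psi_Z$, where $Z$ runs over finitely many sectors, $\psi'$ is supported in $\mathcal U_0$, and $\psi_Z$ is supported in $\mathcal U\cap Z\cap\{1/3\leq|\eta|\leq4\}$. Up to a rotation, these functions depend only on $d$ and $k$. We fix $q$ so that Proposition \ref{mini} applies for every $k\leq d$.

Let $S=\sum_\xi|f_{0,\xi}|^2$, so that $\|S\|_q\leq1$. The diagonal terms in \eqref{spec} have spectrum in $\{\eta=0\}$. Hence
$$\psi_i(yD)F_i=0\quad(i\geq1),\qquad\psi'(yD)F_0=\psi'(yD)S.$$

\smallskip
\emph{Step 2: interactions within a part.} For each $Z$, partition $\Xi_0$ by Lemma \ref{part}, with $\mu(\xi)=\|f_{0,\xi}\|_{2q}^2$. Let $f_B$ be the corresponding parts of $f_0$, and set
$$H_Z=\sum_B|f_B|^2,\qquad g_Z=\one_Z(D)(H_Z-S),\qquad W=S+\sum_iF_i+\sum_Z(H_Z+|g_Z|).$$
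We have $\|H_Z\|_q\leq A$. The function $g_Z$ is real, and Lemma \ref{aver} gives $\|g_Z\|_q\leq\kappa_mA$ with $\kappa_m=Cm^C2^{-cm}\to0$. In particular $\|W\|_q\leq CA$, uniformly in $m$. Furthermore,
$$\psi_Z(yD)F_0=\psi_Z(yD)g_Z+\sum_{B\neq B'}\psi_Z(yD)\langle f_B,f_{B'}\rangle.$$
Proposition \ref{mini} and Lemma \ref{square} therefore yield
\begin{equation}\label{a3}
\|\min_iF_i\|_q^q\leq C\delta^\beta A^q+C\delta^{-2}(1+\kappa_m^qA^q)+C_m\delta^{-2}J,
\end{equation}
where
$$J=\max_{Z,\,B\neq B'}\iint_{\mathcal G}W^{q-2}|\psi_Z(yD)\langle f_B,f_{B'}\rangle|^2\,\frac{\mathrm dz\dd y}y.$$
If $k=d$, then $J=0$. In Steps 3 to 5 we assume that $k<d$.

\smallskip
\emph{Step 3: summation over the scales.} Fix $Z,B,B'$, and let $L$ be given by Lemma \ref{part}$(ii)$. Suppose that a pair $(\xi,\xi')\in B\times B'$ contributes to $\psi_Z(yD)\langle f_B,f_{B'}\rangle$. By the definitions of sectors and of admissible functions,
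$$|L(\xi)|+|L(\xi')|=|L(\xi)-L(\xi')|\in[c/y,C/y].$$
Take $\omega\in C_c^\infty(\R\setminus\{0\})$ with values in $[0,1]$, equal to $1$ where $c/2\leq|s|\leq C$. For such a pair,
$$1=\omega(yL(\xi))+\big(1-\omega(yL(\xi))\big)\,\omega(yL(\xi')).$$
Thus $\psi_Z(yD)\langle f_B,f_{B'}\rangle$ is a sum of two terms of the form $\psi_Z(yD)\langle g,g'\rangle$, up to the order of the factors. Here $g$ is $\omega(yL(D_x))f_B$ or $\omega(yL(D_x))f_{B'}$, and $g'$ is $f_{B'}$ or $(1-\omega(yL(D_x)))f_B$ respectively. In both cases,
\begin{equation}\label{a4}
\int_0^\infty[g]^2\,\frac{\mathrm dy}y\leq C,\qquad[g']\leq1,\qquad P_y*|g'|^2\leq CW(\cdot,y).
\end{equation}
The last bound follows from \eqref{harnack}, because $\omega(yL(D_x))$ is the convolution with a bounded measure that decays rapidly at scale $y$.

We shall prove that, for each fixed $y$ and all $\lambda\geq1$,
\begin{equation}\label{a5}
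\int_{(z,y)\in\mathcal G}W^{q-2}|\psi_Z(yD)\langle g,g'\rangle|^2\dd z\leq C[g]^2\big(\lambda^{2-2q}A^q+\lambda\delta^{-1}AA_{k+1}^{q-1}\big).
\end{equation}
The proof is the same for the other order of the factors. By homogeneity in $g$, we may assume that $[g]=1$.

\smallskip
\emph{Step 4: a larger configuration.} Take a smooth non-negative partition of unity $\sum_j\varphi(\cdot-j)=1$ on $\R^d$, where $j$ runs over a lattice and the support of $\varphi$ has diameter at most $\epsilon_0/100$. Set
$$g_j=\varphi(yD_x-j)g,\quad g_l'=\varphi(yD_x-l)g',\quad U_j=P_y*|g_j|^2,\quad U_l'=P_y*|g_l'|^2.$$
Then $\sum[g_j]^2\leq1$ and $\sum[g_l']^2\leq1$, so $U=\sum U_j$ satisfies $\|U\|_q\leq A$. Parseval's identity in $l$ gives
$$\sum_l|g_l'(t,x)|^2\leq C\int|\widehat\varphi(v)|\,|g'(t,x+yv)|^2\dd v.$$
Hence $\sum U_l'\leq CW$, by \eqref{harnack} and \eqref{a4}. Write $j\sim l$ if $\psi_Z(yD)\langle g_j,g_l'\rangle\neq0$. Each index has a bounded number of partners, and so
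\begin{equation}\label{a6}
|\psi_Z(yD)\langle g,g'\rangle|\leq CY,\qquad\text{where}\quad Y=\sum_{j\sim l}\sqrt{U_jU_l'}\leq C\sqrt{UW}.
\end{equation}

If $j\sim l$, the frequency sets of $g_l',f_1,\dots,f_k,g_j$ form a $(k+1)$-configuration. Indeed, there are frequencies $\xi$ of $g_j$ and $\xi'$ of $g_l'$ whose difference $\eta$ satisfies
$$1/(3y)\leq|\eta|\leq2\epsilon_0\rho,\qquad|e_i\cdot\eta|<3\epsilon_k|\eta|\quad(1\leq i\leq k).$$
Take $\xi'$ as base point and $|\eta|/2$ as radius. Let $e_{k+1}$ be the direction of the component of $\eta$ orthogonal to $e_1,\dots,e_k$. The two new sets have diameter at most $\epsilon_0|\eta|/30$, the base point has moved by at most $\epsilon_0\rho$, and $\epsilon_{k+1}=100d\epsilon_k$. The required inclusions follow.

Poisson averaging preserves the class of densities under consideration. If $f$ is a wave, then $P_y*|f|^2=|\tilde f|^2$, where $\tilde f(z)=f(z-\cdot)$ takes values in the Hilbert space $L^2(P_y(v)\dd v)$. This is a wave with the same frequencies, and $[\tilde f]\leq[f]$ by Minkowski's inequality. With $\tilde U_j=U_j/[g_j]^2$ and $\tilde U_l'=U_l'/[g_l']^2$, we conclude that, for $j\sim l$,
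\begin{equation}\label{a7}
\big\|\min\big(\tilde U_j,\tilde U_l',F_1(\cdot,y),\dots,F_k(\cdot,y)\big)\big\|_q\leq A_{k+1}.
\end{equation}

\smallskip
\emph{Step 5: proof of \eqref{a5}.} Where $Y>\lambda W$, the bound \eqref{a6} gives $W\leq CU/\lambda^2$. There,
$$W^{q-2}Y^2\leq CUW^{q-1}\leq C\lambda^{2-2q}U^q,$$
which accounts for the first term of \eqref{a5}. Elsewhere, $W^{q-2}Y^2\leq\lambda YW^{q-1}$. Since $q-1\leq1/2$,
$$\sqrt{\tilde U_j\tilde U_l'}\,W^{q-1}\leq\min(\tilde U_j,\tilde U_l',W)^{q-1}\max(\tilde U_j,\tilde U_l',W).$$
On $\mathcal G$ we have $W\leq F_i/\delta$ for every $i$. By H\"older's inequality and \eqref{a7}, the integral of the right-hand side over $\{z:(z,y)\in\mathcal G\}$ is at most $C\delta^{-1}AA_{k+1}^{q-1}$. As $\sum_{j\sim l}[g_j][g_l']\leq C$, the estimate \eqref{a5} follows.

\smallskip
\emph{Step 6: conclusion.} Combining \eqref{a3}, \eqref{a4} and \eqref{a5}, we obtain for every $k\leq d$
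$$A_k^q\leq\big(C\delta^\beta+C\delta^{-2}\kappa_m^q+C_m\delta^{-2}\lambda^{2-2q}\big)A^q+C\delta^{-2}+C_m\lambda\delta^{-3}AA_{k+1}^{q-1}.$$
Choose $\delta$ small, then $m$ large, then $\lambda$ large, and apply Young's inequality to the last term. This proves \eqref{induction}, and with it Proposition \ref{integ}.

\end{document}
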